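\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}

\newcommand{\Hb}{\mathcal H_b}
\newcommand{\Mb}{\mathcal M_b}
\newcommand{\Au}{\mathcal A_u}
\newcommand{\zC}{\mathbb C}
\newcommand{\zN}{\mathbb N}
\newcommand{\zZ}{\mathbb Z}
\newcommand{\zF}{\mathbb F}
\newcommand{\zU}{\mathbb U}
\newcommand{\zE}{\mathbb E}
\newcommand{\cB}{\overline B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The corona problem on classical Banach spaces]{The corona problem for algebras of analytic functions on classical Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether homomorphisms on the algebra $\Hb(X)$ of entire functions of bounded type can be approximated by evaluations at points of $X$. For $X=L_1(\mu)$, and in particular for $\ell_1$, we show that every continuous homomorphism is the limit of a bounded net of evaluations. Hence the corona theorem holds for $\Hb(X)$ and for the algebra $\Au(B_X)$ of uniformly continuous holomorphic functions on the ball. On Hilbert space, and on every infinite-dimensional superreflexive space, we construct four functions of bounded type which are jointly bounded away from zero on each bounded set and have a common zero in the spectrum. The corona theorem for $\Au(B_X)$ turns out to hold for an infinite-dimensional $L_p(\mu)$ exactly when $p=1$, and for $C(K)$ exactly when $K$ is scattered.
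\end{abstract}

\subjclass[2020]{46G20, 46J15, 46G25, 32A38.}

\maketitle

Let $X$ be a complex Banach space and let $\Hb(X)$ be the Fr\'echet algebra of entire functions on $X$ that are bounded on bounded sets. Its spectrum $\Mb(X)$ is the set of nonzero continuous homomorphisms $\Hb(X)\to\zC$, with the Gelfand topology. It was first investigated by Aron, Cole and Gamelin \cite{ACG}. The spectrum contains the evaluations $\delta_x$, $x\in X$, but it is usually much larger. The standard way to produce further elements is to take limits of bounded nets of evaluations, and a basic question is whether this produces all of them.

This is a corona problem. One says that the \emph{corona theorem holds for $\Hb(X)$} if $X$ is dense in $\Mb(X)$. It \emph{holds for $\Au(B_X)$}, the Banach algebra of uniformly continuous holomorphic functions on the unit ball, if $B_X$ is dense in the spectrum of that algebra. The second statement implies that every element of $\Mb(X)$ is the limit of a bounded net of evaluations, and so it implies the first.

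By \cite[Corollary 4.7]{ACG}, every homomorphism agrees on polynomials with the limit of a possibly unbounded net of evaluations. Davie and Gamelin \cite{DG} showed that evaluations at points of $X''$ are limits of bounded nets. Carando, Dimant and Rodr\'iguez \cite{CDR} extended this to higher duals, after proving that for spaces such as $\ell_1$ the fourth dual gives new homomorphisms in every fiber. Both corona theorems are trivially true when $X'$ generates a dense subalgebra of $\Hb(X)$, as happens for $c_0$. In that case the spectrum is just $X''$. According to \cite{CGMS}, the question was open for every space with a larger spectrum; for $\Au(B_{\ell_p})$ it is recorded as open in \cite{CDR2}. Work has concentrated on a weaker statement, the cluster value theorem \cite{ACGLM,CGMS,JO}, which holds for $\Au(B_{\ell_2})$ by \cite{ACGLM}.

Here we solve the corona problem for $\Au(B_X)$ on all $L_p$ and $C(K)$ spaces. Both answers occur.

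In Section \ref{S1} we prove the corona theorem for $\Au(B_X)$ and for $\Hb(X)$ when $X=L_1(\mu)$. In particular, \textbf{every} element of $\Mb(\ell_1)$ is a limit of evaluations along an ultrafilter on a ball. The closest precedent is Lempert's solution of the $\overline\partial$-equation on $\ell_1$ \cite{Lem}. Our proof does not use that equation. It relies on sampling the coordinates of a point at random.

In Section \ref{S2} we show that the corona theorem for $\Au(B_X)$ \textbf{fails on Hilbert space}. It fails as well on every infinite-dimensional superreflexive space and on $C(K)$ for non-scattered $K$, whatever equivalent norm is used. In fact, on these spaces there are $f_1,\dots,f_4\in\Hb(X)$ and $\varphi\in\Mb(X)$ such that
\[
\varphi(f_1)=\dots=\varphi(f_4)=0\quad\text{and}\quad\inf_{\|x\|\le R}\sum_j|f_j(x)|>0\ \text{ for every }R.
\]
Thus the analytic Nullstellensatz fails in $\Hb(X)$, and no bounded net of evaluations converges to $\varphi$. We do not decide whether an unbounded net can converge to $\varphi$, so the density of $X$ in $\Mb(X)$ remains open for these spaces.

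The counterexample is first built on a sequence of specially normed finite-dimensional spaces. Section \ref{S3} contains the tool that moves it to $\ell_\infty^N$ and to $\ell_2^N$. The constructions adapt ideas from secret sharing and interactive proofs, which are credited where they appear. In a related spirit, Bri\"et, Naor and Regev \cite{BNR} used locally decodable codes to study projective tensor products.

\subsection*{Definitions and notation}

We write $B_X$ and $\cB_X$ for the open and closed unit balls, and $\|f\|_A=\sup_A|f|$. For $k$-tuples we put $|f|=\sum_j|f_j|$ and $f\cdot g=\sum_jf_jg_j$. Polynomials are continuous and holomorphic, not necessarily homogeneous, and $\|P\|=\|P\|_{B_X}$. The homogeneous parts of $P$ have norm at most $\|P\|$. If $P$ belongs to the space $\mathcal P(^mX)$ of $m$-homogeneous polynomials, then $P^\vee$ denotes its symmetric $m$-linear form, and $\|P^\vee\|\le e^m\|P\|$. See \cite{Din} for background.

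By \cite[Section 2]{ACG}, the \emph{radius} of $\varphi\in\Mb(X)$ is given by
\begin{equation}\label{radius}
R(\varphi)=\inf\{r>0:\ |\varphi(f)|\le\|f\|_{rB_X}\text{ for all }f\}
=\limsup_m\big\|\varphi|_{\mathcal P(^mX)}\big\|^{1/m}.
\end{equation}
Polynomials are dense in $\Au(B_X)$, and the spectrum of this algebra is $\{\varphi:R(\varphi)\le1\}$. By Gelfand theory, the corona theorem holds for $\Au(B_X)$ if and only if $f\cdot g=1$ is solvable in $\Au(B_X)^k$ whenever $f\in\Au(B_X)^k$ and $\inf_{B_X}|f|>0$.

We write $[n]=\{1,\dots,n\}$, $\zU$ for the group of fourth roots of unity, and $\zE$ for expectation.

\section{The corona theorem on $L_1$-spaces}\label{S1}

This section is devoted to the following result.

\begin{thm}\label{thmL1}
Let $X=L_1(\mu)$ for an arbitrary measure $\mu$. Then the corona theorem holds for $\Au(B_X)$.
\end{thm}

\begin{cor}
Let $X=L_1(\mu)$. Every $\varphi\in\Mb(X)$ is the limit of a net $(\delta_{x_\alpha})$ with $\|x_\alpha\|\le R(\varphi)$. If $f\in\Hb(X)^k$ and $|f|$ is bounded away from zero on each bounded set, then $f\cdot g=1$ for some $g\in\Hb(X)^k$.
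\end{cor}

The first assertion follows from the theorem by dilation. It implies that $f_1,\dots,f_k$ have no common zero in $\Mb(X)$. The second assertion then follows from a theorem of Arens \cite{Are}: finitely many elements of a commutative unital Fr\'echet algebra with no common zero in its spectrum generate the whole algebra.

We work first on $\ell_1(I)$, where $I$ is any set. To a finitely supported probability $\pi$ on $I$ we associate the polydisc
\[
\Delta_\pi=\{x:\ |x_i|\le\pi_i\text{ for all }i\}\subset\cB_{\ell_1(I)}.
\]
On $\Delta_\pi$, a polynomial essentially depends on a number of linear functionals that is bounded independently of $\pi$. This is a spectral form of the weak regularity lemma of Frieze and Kannan \cite{FK}, which we now set up.

Fix a polynomial $f:\ell_1(I)\to\zC^k$. Let $T$ run over the symmetric forms of the nonconstant homogeneous parts of $f_1,\dots,f_k$, and put $\lambda=1+\sum_T\|T\|$. If $T$ is $m$-linear, we regard $(i_2,\dots,i_m)\mapsto T(x,e_{i_2},\dots,e_{i_m})$ as an element of $L_2(\pi^{m-1})$. Let $S_\pi x$ be $\lambda^{-1}$ times the orthogonal sum of these elements. Then $S_\pi$ is a contraction from $\ell_1(I)$ into a Hilbert space. Replacing one variable at a time and using the Cauchy--Schwarz inequality, we get
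\begin{equation}\label{lip}
|f(h\pi)-f(h'\pi)|\le L\,\|S_\pi(h\pi-h'\pi)\|\qquad(h,h'\in\cB_{L_2(\pi)}),
\end{equation}
where $L$ depends only on $k$ and on bounds for the degree and the norm of $f$.

The operator $\Sigma h=S_\pi(h\pi)$ on $L_2(\pi)$ has squared Hilbert--Schmidt norm $\sum_i\pi_i\|S_\pi e_i\|^2\le1$. Write its singular value decomposition as
\[
\Sigma h=\sum_ls_l\langle h,u_l\rangle v_l,\qquad s_1\ge s_2\ge\dots>0.
\]
Then $s_l\le l^{-1/2}$. Also $\|u_l\|_\infty\le1/s_l$, because $s_lu_l(i)=\langle v_l,S_\pi e_i\rangle$. Finally, define a contraction
\[
\Lambda_\pi:\ell_1(I)\to\ell_2,\qquad\Lambda_\pi x=(\langle S_\pi x,v_l\rangle)_l,
\]
where the finite sequence is completed with zeros.

Our first lemma says that polarization costs nothing, in exponential scale, along the powers of a fixed polynomial. On finite-dimensional spaces this is contained in \cite{DGR}.

\begin{lem}\label{powers}
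If $P\in\mathcal P(^m\ell_1(I))$, then $\limsup_K\|(P^K)^\vee\|^{1/K}\le\|P\|$.
\end{lem}

\begin{proof}
Assume $\|P\|=1$, put $N=mK$ and fix $i_1,\dots,i_N\in I$. The polynomial $p(z)=P(\sum_jz_je_{i_j})$ on $\ell_1^N$ has norm at most one. We have to estimate
\[
(P^K)^\vee(e_{i_1},\dots,e_{i_N})=\frac1{N!}\,\partial_1\cdots\partial_N\,p^K.
\]

Apply the construction above to $p$, with $\pi$ uniform on $[N]$. Given $\eta>0$, let $U$ be the projection onto the span of those $u_l$ with $s_l\ge\eta$. There are at most $\eta^{-2}$ of them, each bounded by $1/\eta$. So $[N]$ can be split into at most $d=d(\eta)$ classes on which each of them oscillates by at most $\eta^2$. If $A$ is the operator of averaging over the classes, then $\|U(1-A)\|\le\eta$, and hence $\|\Sigma(1-A)\|\le2\eta$. Put $p_1=p\circ A$ and $p_2=p-p_1$. Given $\eps>0$, by \eqref{lip} we can choose $\eta=\eta(m,\eps)$ so that $|p_2|\le\eps^{2m}$ on $\Delta_\pi$.

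For $S\subset[N]$ let $\partial_S=\prod_{j\in S}\partial_j$. The Cauchy inequalities give
\[
|\partial_Sp_2^b|\le N^{mb}\eps^{2mb}\qquad(|S|=mb).
\]
They also show that every $r\in\mathcal P(^n\ell_1^d)$ satisfies
\[
\|r^\vee\|\le\|r\|\max_{|\alpha|=n}\frac{\alpha!\,n^n}{n!\,\alpha^\alpha}\le(n+1)^d\|r\|.
\]
Here we used that $n!\alpha^\alpha/(\alpha!n^n)$ is the largest of the at most $(n+1)^d$ probabilities of the multinomial law with parameter $\alpha/n$. As $A$ is a contractive projection onto a copy of $\ell_1^{d'}$ with $d'\le d$, we obtain
\[
|\partial_Sp_1^a|\le(N+1)^d(ma)!\qquad(|S|=ma).
\]
For $a+b=K$ we have $(ma)!\,N^{mb}/N!\le e^{mb}$ and $\binom N{mb}\eps^{mb}\le(1+\eps)^N$. So the Leibniz rule yields
\[
\frac1{N!}|\partial_{[N]}(p_1^ap_2^b)|\le(N+1)^d(1+\eps)^N(e\eps)^{mb}.
\]
Summing with the weights $\binom Kb$, we get
\[
\|(P^K)^\vee\|\le(N+1)^d(1+\eps)^N\big(1+(e\eps)^m\big)^K.
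\]
Take $K$th roots, let $K\to\infty$, and then let $\eps\to0$.
\end{proof}

Next we solve the B\'ezout equation approximately on each polydisc, with uniform control. The compactness argument is modelled on that of Lov\'asz and Szegedy \cite{LS}.

\begin{lem}\label{local}
Suppose that $|f|\ge\delta>0$ on $\cB_{\ell_1(I)}$. There is a finite set $\mathcal G$ of polynomials $\ell_2\to\zC^k$ such that, for every $\pi$, some $G_\pi\in\mathcal G$ satisfies
\[
|1-f(x)\cdot G_\pi(\Lambda_\pi x)|\le\tfrac14\qquad(x\in\Delta_\pi).
\]
\end{lem}

\begin{proof}
Enumerate as $G_1,G_2,\dots$ the polynomials $\ell_2\to\zC^k$ in finitely many coordinates with Gaussian rational coefficients. If the lemma is false, then for every $n$ there is a $\pi_n$ for which $G_1,\dots,G_n$ all fail. The convex compact sets $C_n=\Lambda_{\pi_n}(\Delta_{\pi_n})$ lie in the compact set $\{w:\sum_ll|w_l|^2\le1\}$. For $\eta\in\{1,\frac12,\frac13,\dots\}$ define, with the singular data of $\pi_n$,
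\[
p_{n,\eta}(w)=f\Big(\sum_{s_l\ge\eta}s_l^{-1}w_l\,u_l\pi_n\Big).
\]
This is a polynomial in the first $\eta^{-2}$ coordinates, whose degree and norm are bounded independently of $n$. By \eqref{lip},
\begin{equation}\label{approx}
|f-p_{n,\eta}\circ\Lambda_{\pi_n}|\le L\eta\quad\text{on }\Delta_{\pi_n}.
\end{equation}
Pass to a subsequence along which $C_n\to C$ in the Hausdorff metric and $p_{n,\eta}\to p_\eta$ for each $\eta$. By \eqref{approx}, as $\eta\to0$ the $p_\eta$ converge uniformly on $C$ to a map $p$. Moreover, $f(x_n)\to p(w)$ whenever $x_n\in\Delta_{\pi_n}$ and $\Lambda_{\pi_n}x_n\to w$. In particular $|p|\ge\delta$ on $C$.

The uniform algebra on $C$ generated by the coordinates has spectrum $C$. Indeed, a character is the evaluation at the barycenter of any of its representing measures, and $C$ is convex and compact. Hence $|1-p\cdot G_j|<\frac14$ on $C$ for some $j$. On the other hand, for $n\ge j$ there are points $x_n\in\Delta_{\pi_n}$ at which $G_j$ fails. A cluster point of $(\Lambda_{\pi_n}x_n)$ gives a contradiction.
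\end{proof}

The solution in Lemma \ref{local} depends on the polydisc, hence on the moduli of the coordinates of $x$. The key point is that it can be chosen from a finite sample of indices drawn according to these moduli.

\begin{lem}\label{sample}
Suppose that $|f|\ge\delta>0$ on $\cB_{\ell_1(I)}$. There are $N\in\zN$ and polynomials $g_{\mathbf i}:\ell_1(I)\to\zC^k$, $\mathbf i\in I^N$, of uniformly bounded degrees and norms, such that
\[
\sum_{\mathbf i\in I^N}|x_{i_1}\cdots x_{i_N}|\,|1-f(x)\cdot g_{\mathbf i}(x)|\le\tfrac12\qquad(\|x\|=1).
\]
\end{lem}

\begin{proof}
For $\mathbf i\in I^N$ let $\pi=\frac1N\sum_je_{i_j}$ and $g_{\mathbf i}=G_\pi\circ\Lambda_\pi$. Fix $x$ of norm one, and choose $i_1,\dots,i_N$ independently with law $(|x_i|)_{i\in I}$. The sum in the statement is then $\zE|1-f(x)\cdot g_{\mathbf i}(x)|$. The unit vectors $y_j=(x_{i_j}/|x_{i_j}|)e_{i_j}$ are independent with mean $x$, and $y=\frac1N\sum_jy_j$ lies in $\Delta_\pi$. Since $\mathcal G$ is finite,
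\begin{equation}\label{compare}
|1-f(x)\cdot g_{\mathbf i}(x)|\le\tfrac14+C\big(|f(y)-f(x)|+\|S_\pi(y-x)\|\big),
\end{equation}
with $C$ independent of $N$, $x$ and $\mathbf i$.

Let $T$ be an $m$-linear form, fix $j_2,\dots,j_m\in[N]$, and let each $z_l$ be either $x$ or $y_{j_l}$. Conditionally on $y_{j_2},\dots,y_{j_m}$, the remaining variables $T(y_j-x,z_2,\dots,z_m)$ are independent and centered. Therefore
\[
\big(\zE|T(y-x,z_2,\dots,z_m)|^2\big)^{1/2}\le\|T\|\Big(\frac{2m}N+\frac1{\sqrt N}\Big).
\]
Averaging over $j_2,\dots,j_m$ shows that $\zE\|S_\pi(y-x)\|^2\to0$ as $N\to\infty$, uniformly in $x$. After telescoping, the same estimate shows that $\zE|f(y)-f(x)|\to0$ uniformly. Now take expectations in \eqref{compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL1}]
Let first $X=\ell_1(I)$. We show that each $\varphi\in\Mb(X)$ lies in the closure of $\{\delta_x:\|x\|\le R(\varphi)\}$. If $R(\varphi)=0$ then $\varphi=\delta_0$, so by dilation we may assume $R(\varphi)=1$.

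If the claim fails, there is a polynomial $f:X\to\zC^k$ with $\varphi(f_j)=0$ for all $j$ and $\inf_{\cB_X}|f|>0$. Take $N$ and $g_{\mathbf i}$ from Lemma \ref{sample}, and define a polynomial $V:X\to\ell_1(I^N)$ by
\[
V(x)=\big(x_{i_1}\cdots x_{i_N}(1-f(x)\cdot g_{\mathbf i}(x))\big)_{\mathbf i}.
\]
By the maximum principle, $\|V\|\le\frac12$. Also $V(x)=x^{\otimes N}-\sum_jf_j(x)W_j(x)$ for certain polynomials $W_j:X\to\ell_1(I^N)$.

Let $P\in\mathcal P(^mX)$ and let $K$ be a multiple of $N$. Grouping the variables in blocks of $N$, we view $(P^K)^\vee$ as an $(mK/N)$-linear form $A$ on $\ell_1(I^N)$ with the same norm. The polynomial $A(V,\dots,V)-P^K$ lies in the ideal generated by the $f_j$. Consequently,
\[
|\varphi(P)|^K=|\varphi(A(V,\dots,V))|\le2^{-mK/N}\|(P^K)^\vee\|.
\]
Lemma \ref{powers} gives $|\varphi(P)|\le2^{-m/N}\|P\|$. By \eqref{radius}, $R(\varphi)\le2^{-1/N}$, which is a contradiction.

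Now let $X=L_1(\mu)$, and let $f\in\Au(B_X)^k$ with $\inf|f|>0$. Put $I=\cB_X$ and define $q:\ell_1(I)\to X$ by $qe_i=i$. By the first part, $(f\circ q)\cdot h=1$ for some $h\in\Au(B_{\ell_1(I)})^k$. Each finite family $\mathcal F$ of disjoint sets of finite positive measure defines a contraction
\[
s_{\mathcal F}:X\to\ell_1(I),\qquad s_{\mathcal F}x=\sum_{A\in\mathcal F}\Big(\int_Ax\,d\mu\Big)e_{1_A/\mu(A)}.
\]
Direct these families by inclusion of the spans of their indicator functions. Then $qs_{\mathcal F}x\to x$ for each $x$. Let $g$ be the pointwise limit of $h\circ s_{\mathcal F}$ along an ultrafilter containing the tails. It is uniformly continuous, it is holomorphic by Montel's theorem, and $f\cdot g=1$.
\end{proof}

\section{Homomorphisms in the corona}\label{S2}

We say that $X$ contains the spaces $\ell_p^N$ \emph{uniformly complemented} if their identity maps factor through $X$ with norms bounded independently of $N$. The main negative result is the following.

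\begin{thm}\label{thmneg}
Let $X$ contain the spaces $\ell_2^N$, or the spaces $\ell_\infty^N$, uniformly complemented. Suppose that there is a non-compact operator from $X$ into $\ell_r$ for some $1\le r<\infty$. Then there are $f\in\Hb(X)^4$ and $\rho>0$ such that
\begin{enumerate}
\item[(i)] $\inf_{RB_X}|f|>0$ for every $R>0$;
\item[(ii)] the equation $f\cdot g=1$ has no bounded holomorphic solution on $\rho B_X$.
\end{enumerate}
In particular, some $\varphi\in\Mb(X)$ is not the limit of any bounded net of evaluations, and the corona theorem fails for $\Au(B_X)$.
\end{thm}

Indeed, by (ii) the $f_j$ lie in a maximal ideal of $\Au(\rho B_X)$. This gives $\varphi\in\Mb(X)$ vanishing at all of them, and (i) excludes bounded nets. The hypotheses do not depend on the choice of an equivalent norm.

\begin{cor}\label{classical}
Let $X$ be infinite-dimensional. The corona theorem for $\Au(B_X)$
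\begin{enumerate}
\item[(a)] fails if $X$ is superreflexive;
\item[(b)] holds for $X=C(K)$ if and only if the compact space $K$ is scattered;
\item[(c)] holds for $X=L_p(\mu)$, $1\le p\le\infty$, if and only if $p=1$.
\end{enumerate}
In each case of failure, the full conclusion of Theorem \ref{thmneg} holds.
\end{cor}

\begin{proof}
(a) A space of nontrivial type contains the $\ell_2^N$ uniformly complemented \cite{FT,Pis}. By \cite{Jam}, a normalized basic sequence $(x_n')$ in $X'$ has an upper $\ell_s$-estimate for some $s>1$. Then $x\mapsto(x_n'(x))_n$ is a non-compact operator into $\ell_{s'}$.

(b) If $K$ is not scattered, it carries an atomless Radon probability \cite{PS}. Integration against a sequence of independent symmetric signs on $K$ gives a non-compact operator into $\ell_2$. Also, $C(K)$ contains the $\ell_\infty^N$ uniformly complemented.

If $K$ is scattered, then $C(K)$ has the Dunford--Pettis property, contains no copy of $\ell_1$, and has a dual with the approximation property. It is well known that $X'$ then generates a dense subalgebra of $\Au(B_X)$; see \cite[Chapter 2]{Din}. So the spectrum is $\cB_{X''}$, and Goldstine's theorem applies.

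(c) Use Theorem \ref{thmL1}, (a) and (b). An infinite-dimensional $L_\infty(\mu)$ is a $C(K)$ space containing $\ell_1$, so $K$ is not scattered.
\end{proof}

Theorem \ref{thmneg} also applies to the trace class and to $c_0\oplus\ell_1$. The last example shows that the corona theorem for $\Au$ is not stable under direct sums.

We now prepare the proof. From here on, all random vectors take finitely many values. An \emph{obstruction} on a sequence $(Z_n)$ of finite-dimensional normed spaces consists of polynomials $F_n:Z_n\to\zC^3$ and random pairs $(\xi_n,\zeta_n)$, with $\xi_n\in\cB_{Z_n}$ and $\zeta_n$ a unimodular scalar, such that:
\begin{enumerate}
\item[(O1)] the first coordinate of $F_n(0)$ is $1$, and $\sup_n\|F_n\|_{RB_{Z_n}}<\infty$ for every $R$;
\item[(O2)] for every $R$ there is $c(R)>0$ with $|F_n|\ge c(R)$ on $R\cB_{Z_n}$ for all $n\ge R$;
\item[(O3)] $\zE|F_n(\xi_n)-(0,0,\zeta_n)|\le1/n$;
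\item[(O4)] $|\zE\,\zeta_nP(\xi_n)|\le\|P\|/n$ for every polynomial $P$ of degree at most $n$.
\end{enumerate}
By (O3), a bounded solution of $F_n\cdot g=1$ would recover $\overline{\zeta_n}$ from $\xi_n$, and (O4) forbids this. The general plan, a sequence of examples whose solutions are forced to be large by averaging, goes back to Cole's counterexample for Riemann surfaces (see \cite{Gam}).

For a summable family $a=(a_i)$ put
\[
\Pi(a)=\prod_j(1-a_j),\qquad\Pi_i(a)=\prod_{j\ne i}(1-a_j),\qquad\psi_i(a)=a_i\Pi_i(a).
\]
The two equations $\Pi(a)=0$ and $\sum_i\psi_i(a)=1$ single out one index, however large $\|a\|_1$ is. We need a quantitative form of this fact.

\begin{lem}\label{leader}
There is an increasing function $C(R)\ge1$ with the following property. If $\|a\|_1\le R$ and $\eps=|\Pi(a)|+|\sum_j\psi_j(a)-1|$, then for some $i$
\[
|1-a_i|+|\psi_i(a)-1|+\sum_{j\ne i}|\psi_j(a)|\le C(R)\,\eps.
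\]
\end{lem}

\begin{proof}
The left side is bounded in terms of $R$, so we may assume $\eps\le\frac12$. Then $\sigma=\sum_j|\psi_j|\ge\frac12$. For $j\ne l$ we have $\psi_j\psi_l=a_ja_l\,\Pi(a)\prod_{s\ne j,l}(1-a_s)$. Choosing $i$ with $|\psi_i|$ maximal, we get
\[
\sigma(\sigma-|\psi_i|)\le\sum_{j\ne l}|\psi_j\psi_l|\le R^2e^R\eps.
\]
This bounds $\sum_{j\ne i}|\psi_j|$, and hence $|\psi_i-1|$. Finally, $1-a_i=a_i\Pi(a)+(1-a_i)(1-\psi_i)$.
\end{proof}

The next example uses Shamir's secret sharing scheme \cite{Sha}: the values of a random polynomial of degree at most $n$ at $n$ points say nothing about its coefficient of degree $n$.

\begin{exa}\label{shamir}
There is a sequence $(E_n)$ of finite-dimensional normed spaces carrying an obstruction.
\end{exa}

\begin{proof}
Let $q>n+1$ be a prime, and let $\Theta$ be the set of polynomials over $\zF_q$ of degree at most $n$. For $\theta\in\Theta$ let $\Gamma_\theta\subset\zF_q^2$ be its graph, and let $\theta_n$ be its coefficient of degree $n$. Put
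\[
\zeta_\theta=\exp(2\pi\sqrt{-1}\,\theta_n/q),\qquad
c_\theta=(1_{\Gamma_\theta},\zeta_\theta1_{\Gamma_\theta})\in\zC^{\zF_q^2}\times\zC^{\zF_q^2}.
\]
Let $E_n$ be the span of the $c_\theta$, with their absolutely convex hull as closed unit ball. Define
\begin{gather*}
\Phi(a,b)=\Big(\Pi(a),\ \sum_ia_i\Pi_i(a)-1,\ \sum_ib_i\Pi_i(a)\Big),\\
F_n(u,v)=\frac1q\sum_{t\in\zF_q}\Phi\big(u(t,\cdot),v(t,\cdot)\big)\qquad((u,v)\in E_n).
\end{gather*}
Let $(\xi_n,\zeta_n)=(c_\theta,\zeta_\theta)$, with $\theta$ uniformly distributed.

The $\ell_1$-norms of $u(t,\cdot)$ and $v(t,\cdot)$ are at most $\|(u,v)\|$, which gives (O1). Condition (O3) holds because $F_n(c_\theta)=(0,0,\zeta_\theta)$. A monomial of degree at most $n$, evaluated at $c_\theta$, equals $\zeta_\theta^s$ with $0\le s\le n$, times a function of the values of $\theta$ at $n$ fixed points. These values are independent of $\theta_n$, and $\zE\zeta_\theta^{s+1}=0$. So the expectation in (O4) vanishes.

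To check (O2), let $x=\sum_\theta a_\theta c_\theta$ with $\|a\|_1\le R$, and put $b_\theta=\zeta_\theta a_\theta$. The third coordinate of $\Phi(a,b)$ is $\sum_\theta\zeta_\theta\psi_\theta(a)$. By Lemma \ref{leader}, its modulus is at least $1-C(R)\eps$. Hence $|\Phi(a,b)|\ge1/C(R)$.

Expand the products in $\Phi(a,b)$, and index the terms by the set $A\subset\Theta$ of indices that they involve. The $t$th summand of $F_n(x)$ consists exactly of the terms for which $\theta\mapsto\theta(t)$ is injective on $A$. If $|A|=s$, injectivity fails for at most $s^2n$ values of $t$. Thus
\[
|F_n(x)-\Phi(a,b)|\le\frac nq\sum_{s\ge2}s^2(1+2s)\frac{R^s}{s!}.
\]
For $q$ large enough, this is at most $1/(2C(R))$ for all $R\le n$.
\end{proof}

To move the obstruction to classical spaces we use the following notion. Let $\mathcal E$ and $\mathcal Z$ be classes of finite-dimensional normed spaces. We say that $\mathcal E$ \emph{lifts to} $\mathcal Z$ if there are constants $m$ and $C$ with the following property. Given $E\in\mathcal E$, $D\in\zN$ and $\eps>0$, there are $Z\in\mathcal Z$, an $m$-homogeneous polynomial $Q:Z\to E$ with $\|Q\|\le C$, and random vectors $\xi^v\in\cB_Z$ for $v\in\cB_E$, such that:
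\begin{enumerate}
\item[(L1)] $\zE\|Q(\xi^v)-v\|\le\eps$ for all $v\in\cB_E$;
\item[(L2)] for each polynomial $P$ on $Z$ of degree at most $D$ there is a polynomial $P^\flat$ on $E$ of degree at most $D$ with
\[
|\zE P(\xi^v)-P^\flat(v)|\le\eps\|P\|\qquad(v\in\cB_E).
\]
\end{enumerate}

\begin{lem}\label{transfer}
If $\mathcal E$ lifts to $\mathcal Z$ and some sequence in $\mathcal E$ carries an obstruction, then so does some sequence in $\mathcal Z$.
\end{lem}

\begin{proof}
Given $n$, take $n'\ge\max\{Cn^m,4n\}$ and lift the $n'$th space, with $D=n$ and $\eps$ small. The polynomials $F_{n'}\circ Q$ satisfy (O1), and they satisfy (O2) with $c(CR^m)$ in place of $c(R)$. Sample $(v,\zeta)=(\xi_{n'},\zeta_{n'})$ and then, conditionally, $\xi=\xi^v$. Since $F_{n'}$ is Lipschitz on bounded sets, (L1) gives (O3) for small $\eps$. By (L2) we have $\|P^\flat\|\le(1+\eps)\|P\|$, so
\[
|\zE\,\zeta P(\xi)|\le\big(\eps+(1+\eps)/n'\big)\|P\|.
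\]
This gives (O4).
\end{proof}

By Example \ref{shamir}, Lemma \ref{transfer} and Theorem \ref{thmlift} below, for $p=\infty$ and for $p=2$ there is an obstruction on a sequence $Z_n=\ell_p^{N_n}$. It remains to place all its terms in one space.

\begin{lem}\label{place}
Let $X$ contain the $\ell_p^N$ uniformly complemented and admit a non-compact operator into $\ell_r$, $r<\infty$. Let $W$ be the $\ell_1$-sum of spaces $Z_n=\ell_p^{N_n}$. Then there are a polynomial $\Psi:X\to W$ and affine maps $\iota_n:Z_n\to X$, uniformly bounded on $2B_{Z_n}$, such that
\[
\sup_{z\in\cB_{Z_n}}\|\Psi(\iota_nz)-z\|\longrightarrow0.
\]
\end{lem}

\begin{proof}
By the gliding hump argument, the operator sends some bounded sequence $(x_l)$ to a sequence equivalent to the basis of $\ell_r$ with complemented span (see \cite[1.a.12 and 2.a.1]{LT}). So there is an operator $x\mapsto(s_l(x))_l$ from $X$ to $\ell_r$ that takes $x_l$ to $e_l$.

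We choose inductively uniformly bounded operators $A_n:Z_n\to X$ and $B_n:X\to Z_n$ with $B_nA_n=\mathrm{id}$, and indices $l_1<l_2<\cdots$, such that
\[
s_{l_j}A_n=0\quad(j<n),\qquad\|(s_lA_n)_{l\ge l_n}\|_{Z_n\to\ell_r}\le1/n.
\]
For the first condition, split a complemented copy of $\ell_p^{nN_n}$ into $N_n$ blocks of $n$ coordinates. Each block contains a unit vector annihilated by $s_{l_1},\dots,s_{l_{n-1}}$, and these vectors span a contractively complemented copy of $Z_n$ in $\ell_p^{nN_n}$. The second condition holds once $l_n$ is large.

Take an integer $K\ge r$ and put
\[
\Psi(x)=\big(s_{l_n}(x)^KB_nx\big)_n,\qquad\iota_nz=x_{l_n}+A_n(z-B_nx_{l_n}).
\]
Then $B_n\iota_nz=z$, and $(s_{l_j}(\iota_nz))_j-e_n\to0$ in $\ell_r$, uniformly for $\|z\|\le1$. The conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmneg}]
Take an obstruction on $Z_n=\ell_p^{N_n}$, for the appropriate $p\in\{2,\infty\}$. We use Grauert's approximation theorem (see \cite[Chapter 5]{For}). It says that a holomorphic map from a neighborhood of a compact convex subset of $\zC^N$ into a complex homogeneous manifold is a uniform limit, on that set, of entire maps into the manifold. We apply it to $F_n$ on $n\cB_{Z_n}$, with target $\zC^3\setminus\{0\}$. After multiplying by a constant close to $1$, we obtain entire maps
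\[
G_n=(1-a_n,b_n,c_n):Z_n\to\zC^3\setminus\{0\},\qquad a_n(0)=0,
\]
with $|G_n-F_n|\le\min\{1/n,|F_n|/2\}$ on $n\cB_{Z_n}$. For every $R$,
\begin{equation}\label{twosided}
0<\inf_n\inf_{R\cB_{Z_n}}|G_n|\le\sup_n\sup_{R\cB_{Z_n}}|G_n|<\infty.
\end{equation}
This follows from (O1) and (O2) for $n\ge R$, and from compactness for the finitely many other indices.

Let $W$ be as in Lemma \ref{place}. By \eqref{twosided} and the Schwarz lemma, $a(z)=(a_n(z_n))_n$ maps bounded subsets of $W$ to bounded subsets of $\ell_1$. Writing $\psi_n=\psi_n(a(z))$, define
\[
h(z)=\Big(\Pi(a(z)),\ \sum_n\psi_n-1,\ \sum_n\psi_nb_n(z_n),\ \sum_n\psi_nc_n(z_n)\Big).
\]
Its finite truncations are entire, uniformly bounded on bounded sets and pointwise convergent. So $h\in\Hb(W)^4$. If $\|z\|\le R$, Lemma \ref{leader} provides an index $n$ with $|G_n(z_n)|\le C_R|h(z)|$, where $C_R$ depends only on $R$. By \eqref{twosided}, $|h|$ is bounded away from zero on bounded sets. Therefore $f=h\circ\Psi$ satisfies (i).

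On $Z_n\subset W$ we have $h=(1-a_n,a_n-1,a_nb_n,a_nc_n)$. Since $h$ is uniformly continuous on bounded sets, (O3) and Lemma \ref{place} give
\[
\zE|f(\iota_n\xi_n)-(0,0,0,\zeta_n)|\longrightarrow0.
\]
Choose $\rho$ with $\iota_n(2B_{Z_n})\subset\rho B_X$ for all $n$. Suppose that $f\cdot g=1$ on $\rho B_X$, with $g$ holomorphic and $|g|\le M$. Then $\zE\,\zeta_ng_4(\iota_n\xi_n)\to1$. But on $\cB_{Z_n}$ the function $g_4\circ\iota_n$ differs from its Taylor polynomial of degree $n$ by at most $2^{-n}M$. So (O4) yields
\[
|\zE\,\zeta_ng_4(\iota_n\xi_n)|\le2^{-n}M+2M/n\longrightarrow0.
\]
This contradiction proves (ii).
\end{proof}

\subsection*{A remark on unbounded nets}

Evaluations at points of higher duals are limits of bounded nets, as one sees by keeping track of the radius in the argument of \cite[Section 1]{CDR}. The same is true of their convolutions, which are iterated limits. So the homomorphism of Theorem \ref{thmneg} is of none of these kinds. On the other hand, our lower bound in (i) decays as $R$ grows. To show that $X$ is not dense in $\Mb(X)$, one would need finitely many functions with a common zero in the spectrum and a joint lower bound on the whole of $X$. We do not know whether such functions exist.

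\section{Polynomial liftings}\label{S3}

In this section we prove the result that was used above.

\begin{thm}\label{thmlift}
\leavevmode
\begin{enumerate}
\item[(a)] The class of all finite-dimensional normed spaces lifts to the class of the spaces $\ell_\infty^N$, with $m=6$.
\item[(b)] The class of the spaces $\ell_\infty^k$ lifts to the class of the spaces $\ell_2^N$, with $m=3$.
\end{enumerate}
\end{thm}

Part (a) rests on a linear statement. Its proof combines the masking of a matrix used by Feige, Kilian and Naor \cite{FKN} with a two-prover commitment in the style of \cite{BGKW}. The last step is a device of Varopoulos \cite{Var}. Tensor products carry the projective norm, and multilinear maps are identified with their linearizations.

\begin{lem}\label{tensor}
Let $E$ be a finite-dimensional normed space. There are integers $N_1,\dots,N_6$ and operators
\[
E\xrightarrow{\ L\ }\ell_\infty^{N_1}\otimes\dots\otimes\ell_\infty^{N_6}\xrightarrow{\ T\ }E
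\]
with $TL=\mathrm{id}$, $\|L\|\le1$ and $\|T\|\le3$.
\end{lem}

\begin{proof}
\emph{Step 1: vectors as random matrices.} Identify $E$ with $\zC^d$ in such a way that $|v_l|\le\|v\|$ for all $l$. Let $J=[d]\times\zU$, and for $v\in\cB_E$ put
\[
\kappa(l,z)=2d\,z\,e_l,\qquad\nu_v(l,z)=\frac{1+\re(\overline zv_l)}{4d}.
\]
Then $\nu_v$ is a probability on $J$, it is real affine in $v$, and $\int\kappa\,d\nu_v=v$. Call a matrix $g\in J^{n\times n}$ \emph{admissible} if
\[
\Big\|\frac1{n^2}\sum_{u,w}x_uy_w\kappa(g_{uw})\Big\|\le2\qquad\text{whenever }|x_u|,|y_w|\le1.
\]
We claim that, for a suitable $n$, each $v\in\cB_E$ has a random admissible matrix all of whose entries have law $\nu_v$.

Let $\eta=1/\sum_{j\in J}\|\kappa(j)\|$. For large $n$ there is $\phi\in(\mathbb R/\zZ)^{n\times n}$ with
\[
\Big|\frac1{n^2}\sum_{u,w}x_uy_w\big(1_A(\phi_{uw})-|A|\big)\Big|\le\eta
\]
for all arcs $A$ and all $x,y$ as above. Indeed, it suffices to obtain a smaller bound for $0$--$1$ vectors $x,y$ and for arcs with endpoints in a fixed finite net. These are $O(4^n)$ conditions. For independent uniform entries, each fails with probability at most $2e^{-cn^2}$, by Hoeffding's inequality. Now split the circle into arcs $A_j$ of lengths $\nu_v(j)$, choose $s$ uniformly on the circle, and put $g_{uw}=j$ if $\phi_{uw}+s\in A_j$. This proves the claim.

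\emph{Step 2: a trilinear map.} Give $J$ the structure of a cyclic group. Let $\Omega$ be the set of pairs $\omega=(g,\varrho)$ with $g$ admissible and $\varrho\in J^n$. Put
\[
\alpha_u(\omega)=(g_{uw}+\varrho_w)_{w\in[n]}\in J^n,\qquad\alpha_w'(\omega)=\varrho_w\in J.
\]
Let $q\ge4^n\max_j\|\kappa(j)\|$ be an integer, and let
\begin{gather*}
Y_0=\ell_\infty\big(\zZ_q;\ell_1(\zZ_q^\Omega)\big),\qquad
Y_1=\ell_\infty\big([n];\ell_1(J^n\times\zZ_q^\Omega)\big),\\
Y_2=\ell_\infty\big([n];\ell_1(J\times\zZ_q^\Omega)\big).
\end{gather*}
Their coordinates are indexed by $(r,c)$, $(u,a,b)$ and $(w,a',b')$ respectively. Call a triple of such indices \emph{consistent} if
\begin{equation}\label{consistent}
\sum_\omega c_\omega=r,\qquad b=c\,1_{\{\alpha_u\ne a\}},\qquad b'=c\,1_{\{\alpha_w'\ne a'\}}.
\end{equation}
Summing over consistent triples, define
\[
T_0(z,x,y)=\frac1{qn^2}\sum z_{r,c}\,x_{u,a,b}\,y_{w,a',b'}\,\kappa(a_w-a').
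\]

We check on extreme points that $\|T_0\|\le3$. Up to unimodular coefficients, these are given by choices $r\mapsto c(r)$, $u\mapsto(a(u),b(u))$ and $w\mapsto(a'(w),b'(w))$. Only those $r$ with $\sum_\omega c(r)_\omega=r$ contribute. For such $r$, let $U_r$ and $W_r$ be the sets of $u$ and $w$ that satisfy the second and third conditions in \eqref{consistent}.

With at most $4^n$ exceptions, each such $r$ has the same pair $(U_r,W_r)$ as another one, say $r'$. The vectors $c(r)$ and $c(r')$ have different sums, so they differ at some $\omega=(g,\varrho)$. By \eqref{consistent}, this forces $\alpha_u(\omega)=a(u)$ for $u\in U_r$, and $\alpha_w'(\omega)=a'(w)$ for $w\in W_r$. Thus $a(u)_w-a'(w)=g_{uw}$ on $U_r\times W_r$. Since $g$ is admissible, the contribution of $r$ has norm at most $2/q$. The exceptional values of $r$ contribute at most $1$ in total.

\emph{Step 3: a right inverse.} Given $v\in\cB_E$, make three independent choices: $g$ as in Step 1, a uniform $\varrho\in J^n$, and a uniform $h\in\zZ_q^\Omega$ subject to $\sum_\omega h_\omega=0$. With $\omega=(g,\varrho)$, consider the extreme points $z,x,y$ with coefficients $1$ given by $c(r)=h+re_\omega$ and
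\begin{align*}
a(u)&=\alpha_u(\omega),& b(u)&=h\,1_{\{\alpha_u\ne a(u)\}},\\
a'(w)&=\alpha_w'(\omega),& b'(w)&=h\,1_{\{\alpha_w'\ne a'(w)\}}.
\end{align*}
For all $r,u,w$ the resulting triple is consistent. It is determined by $c(r)$, $a(u)$ and $g_{uw}$. These three are independent, and the first two are uniform on $\{c:\sum_\omega c_\omega=r\}$ and on $J^n$. Hence the tensor $\tau(v)=\zE\,z\otimes x\otimes y$ has entries
\[
q^{1-|\Omega|}\,|J|^{-n}\,\nu_v(a_w-a')
\]
at consistent triples, and $0$ elsewhere. So $\tau$ is real affine, $\|\tau(v)\|\le1$ and $T_0\tau(v)=v$. It follows that $L_0v=\frac14\sum_{s\in\zU}\overline s\,\tau(sv)$ extends to a complex linear contraction with $T_0L_0=\mathrm{id}$.

\emph{Step 4: passing to $\ell_\infty$.} It suffices to factor the identity of $\ell_\infty(A;\ell_1(G))$ contractively through $\ell_\infty(A\times\widehat G)\otimes\ell_\infty(A\times\widehat G)$, for a finite set $A$ and a finite cyclic group $G$. Let $\chi_{a,s}$ be the function $(a',\chi)\mapsto1_{\{a'=a\}}\chi(s)$, and send $e_{a,s}$ to $\chi_{a,s}\otimes\chi_{a,s}$. An extreme point $\sum_a\lambda_ae_{a,s(a)}$ goes to
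\[
\zE\Big(\sum_a\epsilon_a\lambda_a\chi_{a,s(a)}\Big)\otimes\Big(\sum_a\epsilon_a\chi_{a,s(a)}\Big),
\]
where the $\epsilon_a$ are independent signs. So this map is a contraction. A left inverse is $x\otimes y\mapsto(\widehat x_a(s)\widehat y_a(s))_{a,s}$, where $\widehat x_a(s)$ are the Fourier coefficients of $x(a,\cdot)$. It is a contraction by Parseval's identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlift}(a)]
Take $T$ and $L$ from Lemma \ref{tensor}. For $v\in\cB_E$ write $Lv=\zE\,z_1\otimes\dots\otimes z_6$, with random $z_l$ of norm at most one. Independently, choose $(D+2)$th roots of unity $\eta_1,\dots,\eta_6$, with density $1+\re(\eta_1\cdots\eta_6)$ with respect to the uniform law. Put $y=(\eta_1z_1,\dots,\eta_6z_6)$.

For $0\le n_l\le D$, the expectation of $\prod_l\eta_l^{n_l}$ is $1$ if all $n_l=0$, is $\frac12$ if all $n_l=1$, and is $0$ otherwise. So the expectation of a nonconstant monomial in $y$ of degree at most $D$ is either $0$ or half an entry of $Lv$. In both cases it is linear in $v$.

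Let $\xi^v=(y^1,\dots,y^M)$ consist of independent copies of $y$, viewed in $\ell_\infty^{M(N_1+\dots+N_6)}$. Put
\[
Q(y^1,\dots,y^M)=\frac2M\sum_{s=1}^MT(y^s).
\]
Then $\|Q\|\le6$. By independence, (L2) holds with no error. Since $\zE\,2T(y)=v$, the law of large numbers gives (L1) for large $M$, uniformly in $v$.
\end{proof}

This averaging is not available in Hilbert space, where the mean of $M$ forms of degree greater than two is not uniformly bounded for the normalized $\ell_2$-norm. We average instead over the edges of a sparse hypergraph.

Let $H$ be a family of three-element subsets of $[n]$, called \emph{edges}. A set $S\subset[n]$ is \emph{closed} if no edge meets it in exactly two points. The \emph{closure} of a set is the smallest closed set containing it. It is obtained in steps, each of which adds the third vertex of an edge.

A tuple $\mathbf u=(u_1,\dots,u_d)\in[n]^d$ is \emph{loose} if some $u_l$ is outside the closure of $\{u_s:s\ne l\}$. It is \emph{regular} if it is not loose and every vertex $u$ in the closure $S$ of $\{u_1,\dots,u_d\}$ satisfies
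\[
\operatorname{mult}(u)+\deg(u)=2.
\]
Here $\operatorname{mult}(u)$ counts the occurrences of $u$ in $\mathbf u$, and $\deg(u)$ counts the edges through $u$ contained in $S$.

\begin{lem}\label{hyper}
Fix $k$ and $D$. For all large $n$ there are disjoint families $H_1,\dots,H_k$ of edges in $[n]$, with union $H$, such that:
\begin{enumerate}
\item[(i)] for each $j$ we have $|H_j|\ge\frac1{12}n^{3/2}\log^2n$ and, for $a\in[0,\infty)^n$,
\[
\sum_{\gamma\in H_j}\prod_{u\in\gamma}a_u\le7\log^2n\,\|a\|_2^3;
\]
\item[(ii)] the number of pairs of intersecting edges of $H_j$ is $o(|H_j|^2)$;
\item[(iii)] for $1\le d\le D$, all but $o(n^{d/2})$ tuples in $[n]^d$ are loose or regular with respect to $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p=n^{-3/2}\log^2n$. Independently for each triple, put it in $H_j$ with probability $p$ for each $j$, and discard it with probability $1-kp$. We show that the properties hold with probability tending to one. The bound on $|H_j|$ follows from the law of large numbers. Property (ii) follows from Markov's inequality, since the expected number of intersecting pairs is $O(pn^3+p^2n^5)$.

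For nonempty $A,B,C\subset[n]$, let $N(A,B,C)$ count the increasing triples in $A\times B\times C$ that form an edge of $H_j$. Put $V=|A||B||C|$ and $s=\max\{|A|,|B|,|C|\}$. Since $\zE e^{N(A,B,C)}\le e^{2pV}$, the inequality
\[
N(A,B,C)\le2pV+4s\log n
\]
fails with probability at most $n^{-4s}$. There are at most $n^{3s}$ choices of $A,B,C$ for each $s$, so we may assume that it always holds. As $n^2(np)^5\to0$, we may also assume that no pair lies in five edges. Then $N(A,B,C)\le4V/s$. Together, the two bounds give
\[
N(A,B,C)\le2pV+4\sqrt{V\log n}.
\]
Integrate this over triples of level sets $A_t=\{u:a_u>t\}$, using
\[
\int_0^\infty|A_t|\,dt\le\sqrt n\,\|a\|_2,\qquad\int_0^\infty|A_t|^{1/2}\,dt\le(1+\log n)^{1/2}\|a\|_2.
\]
For large $n$ this proves (i).

For (iii), define the \emph{weight} of a hypergraph with $s$ vertices and $t$ edges as $w=s-\frac32t$. The expected number of its copies in $H$ is at most $n^{w+o(1)}$. Each step in the formation of a closure lowers the weight by $\frac12$. So we may assume that the closure of any set of at most $D$ vertices has at most $3D$ vertices.

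Suppose that $\mathbf u$ is not loose. For each entry of multiplicity one, choose a shortest sequence of steps that produces it from the other entries. Let $\Gamma_0$ consist of the entries of $\mathbf u$ and of all vertices and edges used in these sequences. By minimality, each intermediate vertex lies in the edge that produces it and in a later one. So $\operatorname{mult}+\deg\ge2$ throughout $\Gamma_0$, with degrees taken in $\Gamma_0$. Summing over its vertices gives $d+3t\ge2s$. Thus $\Gamma_0$ has weight at most $d/2$, with equality only if $\operatorname{mult}+\deg=2$ throughout.

The hypergraph induced on the closure of $\mathbf u$ is obtained from $\Gamma_0$ by successively adding edges with at least two old vertices. Each such edge lowers the weight by at least $\frac12$. If $\mathbf u$ is not regular, the induced hypergraph therefore has weight at most $(d-1)/2$. There are boundedly many possibilities for it and for the position of $\mathbf u$ in it. Markov's inequality now gives (iii).
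\end{proof}

We next encode $v\in\cB_{\ell_\infty^k}$ in random labels on the edges. Let $\alpha_u,\beta_u$, $u\in[n]$, be independent and uniform in $\zU$. Put $x_u=\alpha_u+\beta_u$, and for an edge $\gamma=\{u,u',u''\}$ define $t_\gamma$ by
\[
\overline{t_\gamma}=\beta_u\alpha_{u'}\alpha_{u''}+\alpha_u\beta_{u'}\alpha_{u''}+\alpha_u\alpha_{u'}\beta_{u''}-2\alpha_u\alpha_{u'}\alpha_{u''}.
\]
Note that $|t_\gamma|\le5$. Given all the $\alpha_u$ and $\beta_u$, choose independent labels $\kappa_\gamma\in\zU$ with
\begin{equation}\label{labels}
\mathbb P(\kappa_\gamma=z\mid\alpha,\beta)=\tfrac14\big(1+\tfrac15\re(\overline z\,v_jt_\gamma)\big)\qquad(\gamma\in H_j).
\end{equation}
These probabilities involve both $v$ and $\overline v$. The function $t_\gamma$ is designed so that $\overline v$ cancels in the moments that matter.

\begin{lem}\label{cancel}
Let $\mathbf u\in[n]^d$ be regular with closure $S$, and fix $z_\gamma\in\zU$ for each edge $\gamma\subset S$. Then
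\[
\zE\big[x_{u_1}\cdots x_{u_d}\,1_{\{\kappa_\gamma=z_\gamma\text{ for all }\gamma\subset S\}}\big]
\]
is a holomorphic polynomial in $v$ of degree at most $d$.
\end{lem}

\begin{proof}
A repeated entry $u$ has degree zero and contributes the factor $\zE x_u^2=0$. So assume that the entries are distinct. They have degree one, and we call them \emph{leaves}. The other vertices of $S$ have degree two. For $\gamma=\{u,u',u''\}$, integration in the variables at $u'$ and $u''$ gives
\begin{equation}\label{cherry}
\zE_{u',u''}[x_{u'}x_{u''}\,\phi]=
\begin{cases}\overline{\beta_u}&\text{if }\phi=t_\gamma,\\0&\text{if }\phi=1\text{ or }\phi=\overline{t_\gamma}.\end{cases}
\end{equation}
If all vertices of $S$ are leaves, the edges in $S$ partition it. By \eqref{labels} and \eqref{cherry}, the expectation is then the product of the numbers $\overline{z_\gamma}v_j/40$, over the edges $\gamma\subset S$, where $\gamma\in H_j$.

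We show that in the remaining case the expectation is zero. Call an edge in $S$ with exactly two leaves a \emph{cherry}, and call its third vertex its \emph{apex}. We claim that some edge $\gamma\subset S$ has two vertices $o,o'$ with the following properties: $o$ is the apex of a cherry other than $\gamma$, and $o'$ is either a leaf or the apex of a cherry other than $\gamma$.

The first step in the formation of $S$ uses a cherry $\gamma_0$. If its apex is also the apex of another cherry, take $\gamma=\gamma_0$. Otherwise fix a leaf $w$ of $\gamma_0$. Let $S_1$ consist of the leaves other than $w$ and the apexes of the cherries other than $\gamma_0$. Since $\mathbf u$ is not loose, $S_1$ is not closed. So some edge $\gamma$, necessarily contained in $S$, meets $S_1$ in exactly two points. The edge $\gamma_0$ meets $S_1$ in one point, and every other edge with two or three leaves is contained in $S_1$. Hence $\gamma$ has at most one leaf, and the claim follows.

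By \eqref{labels}, our expectation is a linear combination of terms
\[
\zE\Big[x_{u_1}\cdots x_{u_d}\prod_{\gamma'\subset S}\phi_{\gamma'}\Big],\qquad\phi_{\gamma'}\in\{1,t_{\gamma'},\overline{t_{\gamma'}}\}.
\]
Integrate out the leaves of the one or two cherries in the claim. By \eqref{cherry}, either the term vanishes, or the variables at $o$ and $o'$ now occur only in
\[
\overline{\beta_o}\,y\,\phi_\gamma,\qquad\text{where }y=x_{o'}\text{ or }y=\overline{\beta_{o'}}.
\]
Integration at $o$ gives zero unless $\phi_\gamma=\overline{t_\gamma}$. In that case it gives $y\,\alpha_{o'}\alpha_{o''}$, where $o''$ is the third vertex of $\gamma$. Finally, $\zE[y\,\alpha_{o'}]=0$ for both choices of $y$.
\end{proof}

It remains to store the labels at the vertices, in such a way that each edge can read its own label while a closed set sees only the labels inside it. For this we use the replicated secret sharing of Ito, Saito and Nishizeki \cite{ISN}.

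\begin{proof}[Proof of Theorem \ref{thmlift}(b)]
Fix $k$, $D$ and $\eps$. Take $H_1,\dots,H_k$ from Lemma \ref{hyper} with $n$ large, and then an integer $M$ much larger than $n$. In what follows, $S$ ranges over all closed subsets of $[n]$, including the empty set.

\emph{The space and the polynomial.} Consider arrays $r=(r_S)_S$ whose entries are pairs
\[
r_S=\big((r_{S,\gamma})_{\gamma\in H},\ m_S\big)\in\zU^H\times[M].
\]
For a vertex $u$ and an edge $\gamma$ put
\[
r^u=(r_S)_{S\not\ni u},\qquad r^\gamma=(r_S)_{S\not\supset\gamma},\qquad\lambda_\gamma(r)=\prod_{S\not\supset\gamma}r_{S,\gamma}.
\]
Let $Z_u$ be the Hilbert space with an orthonormal basis $e(u,r^u)$ indexed by the possible values of $r^u$. Let $Z=\bigoplus_uZ_u$. For $z=(z_u)\in Z$ define
\[
T_\gamma(z)=\sum_{r^\gamma}\lambda_\gamma(r)\prod_{u\in\gamma}z_u(r^u),\qquad
Q_j(z)=\frac{80\,n^{3/2}}{|H_j|}\sum_{\gamma\in H_j}T_\gamma(z).
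\]

A closed set that does not contain $\gamma$ misses at least two of its vertices. So each entry of $r^\gamma$ occurs in two or three of the factors $z_u(r^u)$. Fix the entries that occur in all three. The sum of the absolute values over the others is the trace of a product of three nonnegative matrices, and is at most the product of their Hilbert--Schmidt norms. Summing over the fixed entries, we get
\[
|T_\gamma(z)|\le\prod_{u\in\gamma}\|z_u\|.
\]
By Lemma \ref{hyper}(i), the cubic polynomial $Q=(Q_j):Z\to\ell_\infty^k$ has norm at most $80\cdot12\cdot7$.

\emph{The random vectors.} Given $v$, choose $\alpha,\beta,\kappa$ as in \eqref{labels}. Then choose $r$ uniformly among the arrays with $\lambda_\gamma(r)=\kappa_\gamma$ for all $\gamma\in H$. Put
\[
\xi^v=\frac1{2\sqrt n}\sum_{u=1}^nx_u\,e(u,r^u)\in\cB_Z.
\]
We have
\[
Q_j(\xi^v)=\frac1{|H_j|}\sum_{\gamma\in H_j}10\,\kappa_\gamma\prod_{u\in\gamma}x_u.
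\]
Since $\zE[\kappa_\gamma\mid\alpha,\beta]=v_jt_\gamma/10$, formula \eqref{cherry} shows that each summand has mean $v_j$. The summands are bounded, and those belonging to disjoint edges are independent. By Lemma \ref{hyper}(ii), the variance of $Q_j(\xi^v)$ tends to zero as $n\to\infty$, uniformly in $v$ and $M$. This gives (L1).

\emph{Proof of} (L2). It suffices to treat $P\in\mathcal P(^dZ)$ with $1\le d\le D$, with error $\eps\|P\|/D$. Write
\[
\zE P(\xi^v)=(2\sqrt n)^{-d}\sum_{\mathbf u\in[n]^d}I_{\mathbf u}(v),
\]
where
\[
I_{\mathbf u}(v)=\zE\big[x_{u_1}\cdots x_{u_d}\,P^\vee\big(e(u_1,r^{u_1}),\dots,e(u_d,r^{u_d})\big)\big].
\]
There are three kinds of tuples.

Suppose that $\mathbf u$ is regular, with closure $S$. None of the $r^{u_l}$ involves $r_S$. If $\gamma\not\subset S$, the constraint $\lambda_\gamma(r)=\kappa_\gamma$ involves $r_{S,\gamma}$, and so it leaves the other $r_{S',\gamma}$ independent and uniform. Hence the conditional law of $(r_{S'})_{S'\ne S}$, given $\alpha,\beta,\kappa$, is determined by the labels $\kappa_\gamma$ with $\gamma\subset S$. It follows that $I_{\mathbf u}(v)$ is a linear combination of the expectations in Lemma \ref{cancel}, with coefficients independent of $v$. We let $P^\flat(v)$ be the total contribution of the regular tuples. It is a polynomial of degree at most $d$.

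Suppose that $\mathbf u$ is loose, say $u_l\notin S$, where now $S$ is the closure of the other entries. The variable $m_S$ is uniform in $[M]$ and independent of all the others. As it varies, $e(u_l,r^{u_l})$ runs through $M$ orthonormal vectors, and the other arguments of $P^\vee$ do not change. The average of these vectors has norm $M^{-1/2}$. So the loose tuples contribute at most $n^{d/2}M^{-1/2}e^d\|P\|$ in total.

Every other tuple satisfies $|I_{\mathbf u}(v)|\le(2e)^d\|P\|$. By Lemma \ref{hyper}(iii), these tuples contribute $o(1)\|P\|$ as $n\to\infty$, uniformly in $v$ and $M$. Choosing first $n$ and then $M$ large enough, we obtain (L2).
\end{proof}

\end{document}
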